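\documentclass[a4paper,fleqn]{article}
\usepackage{a4wide}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{question}{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\zero}{\mathtt{0}}
\newcommand{\one}{\mathtt{1}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Cl}{Cl}

\begin{document}
\title{Twisted equations in free groups are undecidable}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
In a twisted equation over a free group, prescribed automorphisms may be applied to the unknowns. Makanin asked in 1986 whether the solvability of such equations is decidable (Kourovka Notebook, Problem 10.26(b)). We show that it is not. In every free group of finite rank at least three, the two commuting automorphisms $b \mapsto ba$ and $c \mapsto ca$ suffice to define all recursively enumerable sets of integers. The proof rests on one equation whose right side depends on two vectors $p,q \in \Z^2$ and which is solvable exactly when $\det(p,q) = 1$. We obtain its solutions by labeling the letters of reversed standard words with lattice points.

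We deduce that the solvability of systems of equations is undecidable in $\Aut(F_n)$ and in $\Out(F_n)$ for all $n \geq 4$. We also show that, with a larger fixed set of automorphisms, already quadratic twisted equations are undecidable.

\medskip
\noindent{\footnotesize\emph{Keywords}: free group, twisted equation, standard word, Diophantine problem, automorphism group}
\end{abstract}

\section{Introduction}
Makanin gives in \cite{Makanin} an algorithm which decides whether an equation in a free group has a solution. In Problem 10.26 of the Kourovka Notebook \cite{Kourovka} he asks what happens when given automorphisms are applied to the unknowns. Part (a) of the problem concerns the equation $u\,\theta(X) = Xv$, which Bogopolski, Martino, Maslakova, and Ventura proved to be decidable \cite{BMMV}. Part (b) asks for an algorithm for the general \emph{twisted equation}
\begin{align*}
  W(\theta_1(X_{i_1}), \ldots, \theta_k(X_{i_k})) = \eps,
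\end{align*}
where $\eps$ is the identity element. Dahmani and Guirardel found one for the case that the automorphisms generate a finite subgroup of the outer automorphism group, and they used it to solve equations in all hyperbolic groups \cite{DG}. Finite twisting groups are studied further in \cite{DE,DFNT}. To our knowledge, the general question has remained open.

We answer it in the negative. Let $F$ be a free group with basis $a,b,c,\ldots$, and let $\varphi\colon b \mapsto ba$ and $\psi\colon c \mapsto ca$ fix the other letters. We prove that no algorithm decides the solvability of equations twisted by $\varphi$ and $\psi$. Thus the theorem of Dahmani and Guirardel fails already for the twisting group $\Z^2$. The central step is to show that the equation
\begin{align*}
  X\varphi(Y)\psi(X)^{-1}Y^{-1} = bc \cdot ca^{j}ba^{i}ba^{i} \cdot (ba^{k}ca^{\ell})^{-1} \cdot (cbb)^{-1}
\end{align*}
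has a solution if and only if $i\ell - jk = 1$. This defines multiplication, and Hilbert's tenth problem does the rest.

The method has parallels with the work of Peltomäki and Whiteland on the square root map \cite{PW}. They view a Sturmian word as the coding of an orbit and recognize an operation on words as an affine map of that orbit. A word equation then turns into a geometric condition. Reversed standard words solve their equation because the two products of consecutive such words differ only in their first two letters. We do not need the square root map itself, but we also use this property of reversed standard words. We write the orbit into the word as exponents of $a$, so that $\varphi$ and $\psi$ become translations. The geometric condition is that two vectors span a parallelogram of signed area one, and the same exchange of two letters produces the solutions.

Equations with additional constraints are known to be undecidable in several settings. Büchi and Senger treat letter counts in free monoids \cite{BS}, and Ciobanu and Garreta treat constraints in the abelianization of a group \cite{CG}. The undecidability of word equations with length constraints was recently announced by Li and by Gambhir; see \cite{Gambhir,Ternary}. For constraints in free-by-cyclic groups, see \cite{CGL}. Our equations carry no constraints, and we use none of these results. Reading a determinant from a commutator is a familiar device in nilpotent groups, where it goes back to Roman'kov \cite{Romankov}. The difficulty in a free group is to find actual solutions while applying only finitely many fixed automorphisms.

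After the preliminaries, we construct the solutions in Section~\ref{sec:labeling} and prove the necessity of the determinant condition in Section~\ref{sec:necessity}. Makanin's question is answered in Section~\ref{sec:makanin}. In Section~\ref{sec:aut} we deduce that ordinary systems of equations are undecidable in $\Aut(F_n)$ and $\Out(F_n)$ for $n \geq 4$; we know of no earlier proof of this. Section~\ref{sec:quadratic} gives a second, independent negative answer to Makanin's question. It needs more automorphisms, but each unknown occurs only twice, as in part (a). The last two sections contain remarks and the cases left open, which include rank two.

\section{Notation and Preliminary Results}
We collect here what we need about free groups, equations, and standard words. A general reference is the book of Lyndon and Schupp \cite{LS}.

\subsection{Free Groups}
The free group with basis $x,y,\ldots$ is denoted by $F(x,y,\ldots)$, and $F_n$ is the free group of rank $n$. We set $[x,y] = xyx^{-1}y^{-1}$. Basis letters are \emph{positive} and their inverses \emph{negative}; a word is positive or negative if all of its letters are. Throughout, $F$ is a free group of finite rank at least three whose basis contains $a$, $b$, and $c$.

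Roots in a free group are unique, and the centralizer of a basis letter $x$ is $\langle x \rangle$. If an element $x$ commutes with $gxg^{-1}$, then $x$ commutes with $g$. We also use two classical theorems.

\begin{proposition}[Nielsen \cite{Nielsen}]\label{prp:nielsen}
  If $x,y$ and $x',y'$ are two bases of a free group of rank two, then $[x',y']$ is conjugate in this group to $[x,y]$ or to $[x,y]^{-1}$.
\end{proposition}

\begin{proposition}[Lyndon \cite{Lyndon}]\label{prp:lyndon}
  If $x^2y^2 = z^2$ in a free group, then $x$ and $y$ commute.
\end{proposition}

A finitely generated subgroup $J$ of a free group has a \emph{Stallings graph} $\Gamma$ \cite{Stallings}. This is a finite connected graph with a base vertex $o$ and with directed edges labeled by basis letters. It is \emph{folded}, meaning that paths without backtracking have reduced labels, and all vertices other than $o$ have degree at least two. Reading labels is an isomorphism from $\pi_1(\Gamma,o)$ onto $J$. Two paths starting at $o$ end at the same vertex if and only if their labels lie in the same right coset of $J$. The reverse of a path $P$ is denoted by $\overline{P}$.

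\subsection{Twisted Equations}
Let $\Phi \subseteq \Aut(F)$. An \emph{equation twisted by $\Phi$} is an equality between two products whose factors are elements of $F$, unknowns $X^{\pm1}$, and expressions $\theta(X)^{\pm1}$ with $\theta \in \Phi$. The unknowns range over $F$. The equation is \emph{quadratic} if each unknown occurs in it exactly twice.

The next observation is usually attributed to Mal'cev. We include the short proof.

\begin{lemma}\label{lem:single}
  Every finite system of equations twisted by $\Phi$ has the same solutions as a single equation twisted by $\Phi$.
\end{lemma}
\begin{proof}
  It is enough to show that the equality
  \begin{align*}
    x^2 \cdot ax^2a^{-1} = (ybyb^{-1})^2
  \end{align*}
  forces $x = y = \eps$, since then two equations $x = \eps$ and $y = \eps$ can be merged into one. By Proposition~\ref{prp:lyndon}, the element $x$ commutes with $axa^{-1}$ and hence with $a$. Taking square roots gives $x^2 = ybyb^{-1}$, that is, $x^2b^2 = (yb)^2$. So $x$ commutes also with $b$, and $x = \eps$. Finally, $b^2 = (yb)^2$ gives $y = \eps$.
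\end{proof}

We use the negative solution of Hilbert's tenth problem in the following form.

\begin{proposition}[Davis, Putnam, Robinson, Matiyasevich; see \cite{Matiyasevich}]\label{prp:dprm}
  For every recursively enumerable set $S \subseteq \Z$ there is a polynomial $P$ with integer coefficients such that $n \in S$ if and only if $P(n,n_1,\ldots,n_k) = 0$ for some integers $n_1,\ldots,n_k$.
\end{proposition}

\subsection{Reversed Standard Words}
Start from the pair of letters $(\zero,\one)$ and apply repeatedly the moves
\begin{align}\label{eq:moves}
  (s,t) \mapsto (st^k,t) \quad \text{and} \quad (s,t) \mapsto (s,ts^k).
\end{align}
For positive exponents $k$, the resulting words are reversals of standard Sturmian words. Every pair so obtained satisfies
\begin{align}\label{eq:exchange}
  st = \zero\one w \quad \text{and} \quad ts = \one\zero w
\end{align}
for some word $w$. In the group $F(\zero,\one)$, the existence of such a $w$ is equivalent to $[s,t] = [\zero,\one]$, and here we may allow negative exponents as well. The \emph{exponent vector} of an element of $F(\zero,\one)$ consists of its exponent sums in $\zero$ and in $\one$. The following fact is well known.

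\begin{lemma}\label{lem:standard}
  There exist $s,t \in F(\zero,\one)$ with exponent vectors $(\alpha,\beta)$ and $(\gamma,\delta)$ such that $[s,t] = [\zero,\one]$ if and only if $\alpha\delta - \beta\gamma = 1$.
\end{lemma}
\begin{proof}
  The moves \eqref{eq:moves} with $k \in \Z$ preserve $[s,t]$. They act on the matrix of exponent vectors as elementary row operations, and these generate $\mathrm{SL}_2(\Z)$. This proves sufficiency. Conversely, in the free nilpotent quotient of class two we have $[s,t] = [\zero,\one]^{\alpha\delta - \beta\gamma}$, and $[\zero,\one]$ has infinite order there.
\end{proof}

\section{The Labeling Map}\label{sec:labeling}
From now on, $\varphi$ and $\psi$ are the automorphisms of $F$ given by $\varphi(b) = ba$ and $\psi(c) = ca$, each fixing the remaining basis letters. They commute. For $p = (p_1,p_2) \in \Z^2$ we write $\tau_p = \varphi^{p_1}\psi^{p_2}$. We set $U = bc$ and $V = cbb$, and
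\begin{align*}
  U_p = \tau_p(U) = ba^{p_1}ca^{p_2}, \qquad V_p = \tau_p(V) = ca^{p_2}ba^{p_1}ba^{p_1}.
\end{align*}
We think of $U_p$ and $V_p$ as the letters $\zero$ and $\one$ carrying the label $p$. On a product of such words, $\varphi$ translates every label by $(1,0)$ and $\psi$ translates every label by $(0,1)$.

Our goal in this section and the next is the following characterization.

\begin{theorem}\label{thm:determinant}
  Let $p,q \in \Z^2$. The equation
  \begin{align}\label{eq:main}
    X\varphi(Y)\psi(X)^{-1}Y^{-1} = UV_pU_q^{-1}V^{-1}
  \end{align}
  has a solution in $F$ if and only if $p_1q_2 - p_2q_1 = 1$.
\end{theorem}

To find solutions, we read a binary word as a walk in $\Z^2$ with steps $p$ and $q$, and we label each letter with the point where its step begins.

\begin{definition}
  Let $p,q \in \Z^2$, and let $z\colon F(\zero,\one) \to \Z^2$ be the homomorphism with $z(\zero) = p$ and $z(\one) = q$. The \emph{labeling map} $\Lambda\colon F(\zero,\one) \to F$ is defined by $\Lambda(\zero) = U$, $\Lambda(\one) = V$, and
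  \begin{align}\label{eq:cocycle}
    \Lambda(uv) = \Lambda(u)\,\tau_{z(u)}(\Lambda(v)) \quad \text{for all } u,v \in F(\zero,\one).
  \end{align}
\end{definition}

Such a map exists. Indeed, let $\Z^2$ act on $F$ by $\tau$. Then $\Lambda$ is the first coordinate of the homomorphism from $F(\zero,\one)$ to $F \rtimes \Z^2$ which sends $\zero$ to $(U,p)$ and $\one$ to $(V,q)$.

As an example, take the reversed Fibonacci words $s = \zero\one\zero$ and $t = \one\zero$ with $p = (1,-1)$ and $q = (-1,2)$. Then
\begin{align*}
  X = \Lambda(s) = U_{(0,0)}V_{(1,-1)}U_{(0,1)} \quad \text{and} \quad Y = \Lambda(t) = V_{(0,0)}U_{(-1,2)},
\end{align*}
and therefore
\begin{align*}
  X\varphi(Y) &= U_{(0,0)}V_{(1,-1)} \cdot U_{(0,1)}V_{(1,0)}U_{(0,2)}, \\
  Y\psi(X)    &= V_{(0,0)}U_{(-1,2)} \cdot U_{(0,1)}V_{(1,0)}U_{(0,2)}.
\end{align*}
Exchanging the first two steps of a walk does not move its later points. So all factors but the first two cancel in the quotient, and \eqref{eq:main} holds. The general case is the same.

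\begin{proposition}\label{prp:sufficiency}
  If $p_1q_2 - p_2q_1 = 1$, then \eqref{eq:main} has a solution.
\end{proposition}
\begin{proof}
  By Lemma~\ref{lem:standard}, there are $s,t,w \in F(\zero,\one)$ satisfying \eqref{eq:exchange} such that $s$ and $t$ have exponent vectors $(q_2,-p_2)$ and $(-q_1,p_1)$. Then
  \begin{align*}
    z(s) = q_2\,p - p_2\,q = (1,0) \quad \text{and} \quad z(t) = -q_1\,p + p_1\,q = (0,1).
  \end{align*}
  Set $X = \Lambda(s)$, $Y = \Lambda(t)$, and $W = \tau_{p+q}(\Lambda(w))$. By \eqref{eq:cocycle},
  \begin{align*}
    X\varphi(Y) &= \Lambda(st) = \Lambda(\zero\one w) = UV_pW, \\
    Y\psi(X)    &= \Lambda(ts) = \Lambda(\one\zero w) = VU_qW.
  \end{align*}
  Multiplying the first line on the right by the inverse of the second gives \eqref{eq:main}.
\end{proof}

\section{Necessity of the Determinant Condition}\label{sec:necessity}
The unknowns in \eqref{eq:main} are arbitrary elements of $F$, so we cannot assume that a solution consists of labeled words. We first erase the labels and show that what remains is written in $U$ and $V$. We then recover $p$ and $q$ by counting occurrences of $a$.

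Let $H = \langle U,V \rangle \leq F(b,c)$. Two cycles labeled $bc$ and $cbb$, joined at their initial vertex, form a folded graph. This is the Stallings graph of $H$. Hence $U,V$ is a basis of $H$, and the four cosets $H$, $Hb$, $Hc$, and $Hcb$ are distinct.

The proof of the next lemma is a graph version of Wicks's description of commutators \cite{Wicks}.

\begin{lemma}\label{lem:wicks}
  If $x,y \in F(b,c)$ and $[x,y] = [U,V]$, then $\langle x,y \rangle = H$.
\end{lemma}
\begin{proof}
  The group $J = \langle x,y \rangle$ is not abelian, so it is free with basis $x,y$. Let $\Gamma$ be its Stallings graph. The cyclically reduced word
  \begin{align*}
    [U,V] = bccbb \cdot (cbbbc)^{-1}
  \end{align*}
  labels a closed path $\omega$ at $o$. Thus also $o$ has degree at least two. As $J$ has rank two, $\Gamma$ has one of three shapes. For each shape we choose a basis of the fundamental group at a branch vertex.
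  \begin{itemize}
    \item Two cycles $E_1$ and $E_2$ meet at one vertex. We choose $E_1$ and $E_2$.
    \item Two disjoint cycles $E_1$ and $E_2$ are joined by an arc $E_3$ from the first to the second. We choose $E_1$ and $E_3E_2\overline{E}_3$.
    \item Three arcs $E_1$, $E_2$, and $E_3$ lead from one vertex to another. We choose $E_1\overline{E}_2$ and $E_3\overline{E}_2$, whose commutator reduces to $E_1\overline{E}_2E_3\overline{E}_1E_2\overline{E}_3$.
  \end{itemize}
  In each case the commutator of the chosen basis is represented by a cyclically reduced closed path
  \begin{align}\label{eq:wicks}
    P_1 \cdots P_k \overline{P}_1 \cdots \overline{P}_k
  \end{align}
  with nonempty pieces $P_i$. Either $k = 3$, or $k = 2$ and $P_1,P_2$ is a basis of the fundamental group at their common endpoint. This description stays valid when we reverse the path or shift it cyclically by whole pieces. Freely homotopic cyclically reduced closed paths are cyclic shifts of each other. So by Proposition~\ref{prp:nielsen} we may assume that $\omega$ is a cyclic shift of \eqref{eq:wicks}.

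  Read cyclically, the label of $\omega$ changes once from positive letters to negative ones and once back. If such a change occurred inside a piece, then a second change of the same kind would occur inside the reversed piece. Hence every piece has a positive or a negative label. There are $k$ pieces of each kind, and the positive ones are consecutive. We may therefore assume that $\omega$ equals \eqref{eq:wicks} and that the labels $A_i$ of the paths $P_i$ are positive. Then
  \begin{align*}
    A_1 \cdots A_k = bccbb \quad \text{and} \quad A_k \cdots A_1 = cbbbc.
  \end{align*}
  The only nonempty prefix of $bccbb$ which is a suffix of $cbbbc$ is $bc$, so $A_1 = U$. The only nonempty suffix of $bccbb$ which is a prefix of $cbbbc$ is $cbb$, so $A_k = V$. Comparing lengths gives $k = 2$. Thus $P_1,P_2$ is a basis of $\pi_1(\Gamma,o)$, and $J = H$.
\end{proof}

Let $\pi\colon F \to F(b,c)$ erase all basis letters other than $b$ and $c$. We have $\pi\tau_p = \pi$, so the subgroup $K = \pi^{-1}(H)$ is invariant under every $\tau_p$. Let $M$ be the free abelian group with one basis element $e_{Hg}$ for each right coset $Hg$ of $H$ in $F(b,c)$. The elements
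\begin{align*}
  \mathbf{u}_1 = e_{Hb}, \qquad \mathbf{u}_2 = e_{H}, \qquad \mathbf{v}_1 = e_{Hcb} + e_{H}, \qquad \mathbf{v}_2 = e_{Hc}
\end{align*}
of $M$ are linearly independent. The counting is done by the following variant of the Fox derivative with respect to $a$.

\begin{lemma}\label{lem:counting}
  There is a homomorphism $D\colon K \to M$ with the following property. If $Z \in K$ and $\pi(Z)$ has exponent vector $(\alpha,\beta)$ in the basis $U,V$, then for all $p \in \Z^2$
  \begin{align}\label{eq:counting}
    D(\tau_p(Z)) - D(Z) = \alpha(p_1\mathbf{u}_1 + p_2\mathbf{u}_2) + \beta(p_1\mathbf{v}_1 + p_2\mathbf{v}_2).
  \end{align}
\end{lemma}
\begin{proof}
  For a word $Z = x_1 \cdots x_n$ in the basis letters and their inverses, set
  \begin{align*}
    D(Z) = \sum_{i\colon x_i = a} e_{H\pi(x_1 \cdots x_i)} - \sum_{i\colon x_i = a^{-1}} e_{H\pi(x_1 \cdots x_i)}.
  \end{align*}
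  Free reduction does not change this value, so $D$ is a function on $F$. If $Z \in K$, then $H\pi(Z) = H$, and hence $D(ZZ') = D(Z) + D(Z')$. Thus $D$ is a homomorphism on $K$, and both sides of \eqref{eq:counting} are homomorphisms in $Z$.

  It remains to check \eqref{eq:counting} on generators. The group $K$ is generated by $U$, $V$, and the elements $gxg^{-1}$ where $g \in F$ and $x$ is a basis letter other than $b$ and $c$. We have $D(U) = D(V) = 0$, and since $Hbc = Hcbb = H$,
  \begin{align*}
    D(U_p) = p_1e_{Hb} + p_2e_H \quad \text{and} \quad D(V_p) = p_2e_{Hc} + p_1e_{Hcb} + p_1e_H,
  \end{align*}
  as required. In $D(gxg^{-1})$ the contributions of $g$ and $g^{-1}$ cancel. What is left is $e_{H\pi(g)}$ if $x = a$ and $0$ otherwise. As $\tau_p(x) = x$ and $\pi(\tau_p(g)) = \pi(g)$, both sides of \eqref{eq:counting} vanish for $Z = gxg^{-1}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:determinant}]
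  One direction is Proposition~\ref{prp:sufficiency}. For the other, let $X,Y$ be a solution of \eqref{eq:main}. Applying $\pi$ gives $[\pi(X),\pi(Y)] = [U,V]$, so $X,Y \in K$ by Lemma~\ref{lem:wicks}. Let $(\alpha,\beta)$ and $(\gamma,\delta)$ be the exponent vectors of $\pi(X)$ and $\pi(Y)$ in the basis $U,V$. Lemma~\ref{lem:standard}, applied in $H$, gives $\alpha\delta - \beta\gamma = 1$.

  All eight factors in \eqref{eq:main} lie in $K$. Applying $D$ and using \eqref{eq:counting}, we obtain
  \begin{align*}
    (\gamma\mathbf{u}_1 + \delta\mathbf{v}_1) - (\alpha\mathbf{u}_2 + \beta\mathbf{v}_2)
    = (p_1\mathbf{v}_1 + p_2\mathbf{v}_2) - (q_1\mathbf{u}_1 + q_2\mathbf{u}_2).
  \end{align*}
  By linear independence, $p = (\delta,-\beta)$ and $q = (-\gamma,\alpha)$. Therefore $p_1q_2 - p_2q_1 = \alpha\delta - \beta\gamma = 1$.
\end{proof}

\section{The Answer to Makanin's Question}\label{sec:makanin}
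We represent the integer $n$ by the element $a^n$. Addition is then the group operation, and Theorem~\ref{thm:determinant} supplies multiplication. This leads to our main theorem.

\begin{theorem}\label{thm:main}
  Let $F$ be a free group of finite rank at least three. For every recursively enumerable set $S \subseteq \Z$ there is an equation $W(N,X_1,\ldots,X_k) = \eps$ twisted by $\{\varphi,\psi\}$ such that
  \begin{align*}
    S = \{n \in \Z\colon W(a^n,X_1,\ldots,X_k) = \eps \text{ has a solution in } F\}.
  \end{align*}
  In particular, the solvability of equations twisted by $\{\varphi,\psi\}$ is undecidable, even for a fixed equation in which only the coefficient $a^n$ varies.
\end{theorem}

\begin{lemma}\label{lem:product}
  Let $N_i = a^{n_i}$ for $i = 1,2,3$. The equation
  \begin{align}\label{eq:product}
    X\varphi(Y)\psi(X)^{-1}Y^{-1} = bc \cdot cN_1baba \cdot (bN_2cN_3a)^{-1} \cdot (cbb)^{-1}
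  \end{align}
  has a solution $X,Y$ if and only if $n_3 = n_1n_2$.
\end{lemma}
\begin{proof}
  This is \eqref{eq:main} with $p = (1,n_1)$ and $q = (n_2,n_3+1)$, for which $p_1q_2 - p_2q_1 = n_3 + 1 - n_1n_2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
  Let $P$ be the polynomial given by Proposition~\ref{prp:dprm}. By naming intermediate results, we rewrite $P = 0$ as a finite system of conditions of the forms $x = 1$, $x + y = z$, and $xy = z$ in integer variables, one of which is $n$.

  For each variable $x$ we take an unknown $N_x$ together with the equation $N_xa = aN_x$, which says that $N_x$ is a power of $a$. We replace $x = 1$ by $N_x = a$ and $x + y = z$ by $N_xN_y = N_z$. We replace $xy = z$ by a copy of \eqref{eq:product} in $N_x,N_y,N_z$ and two new unknowns. By Lemma~\ref{lem:product}, the resulting system has a solution with $N_n = a^m$ if and only if $m \in S$. Lemma~\ref{lem:single} turns the system into one equation. For the last claim, choose a set $S$ which is not recursive.
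\end{proof}

\section{Equations in Automorphism Groups of Free Groups}\label{sec:aut}
The \emph{Diophantine problem} of a finitely generated group $G$ asks whether a given finite system of equations with coefficients in $G$ has a solution in $G$. These equations are not twisted.

\begin{theorem}\label{thm:aut}
  For every $n \geq 4$, the Diophantine problems of $\Aut(F_n)$ and $\Out(F_n)$ are undecidable.
\end{theorem}

The plan is to find a copy of $F$ which is a centralizer and on which $\varphi$ and $\psi$ act by conjugation. Write $F_n = F * \langle d \rangle$. For $w \in F$, let $\lambda_w$ and $\rho_w$ be the automorphisms of $F_n$ which fix $F$ pointwise and satisfy
\begin{align*}
  \lambda_w(d) = w^{-1}d \quad \text{and} \quad \rho_w(d) = dw.
\end{align*}
Both $w \mapsto \lambda_w$ and $w \mapsto \rho_w$ are homomorphisms, and their images commute. We write $\iota_g$ for the inner automorphism $x \mapsto gxg^{-1}$. An inner automorphism fixing $a$ and $b$ is trivial.

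\begin{lemma}\label{lem:centralizer}
  Suppose that $\theta \in \Aut(F_n)$ commutes with every $\lambda_w$ modulo inner automorphisms. Then $\theta = \iota_g\rho_v$ for some $g \in F_n$ and $v \in F$.
\end{lemma}
\begin{proof}
  We first show that a conjugacy class of $F_n$ is fixed by all $\lambda_w$ if and only if it meets $F$. One direction is clear. A class which does not meet $F$ is represented by a cyclically reduced word $f_1d^{e_1} \cdots f_kd^{e_k}$ with $k \geq 1$, $f_i \in F$, and $e_i = \pm1$; we read the indices modulo $k$. The map $\lambda_w$ multiplies $f_i$ on the left by $w$ if $e_{i-1} = -1$ and on the right by $w^{-1}$ if $e_i = 1$. If $e_{i-1} \neq e_i$, then $f_i$ is nontrivial and is either unchanged or conjugated. So no letters $d$ cancel. At least one $f_i$ is replaced by $wf_i$, by $f_iw^{-1}$, or by $wf_iw^{-1}$ with $f_i \neq \eps$. This element takes infinitely many values as $w$ ranges over $F$. The length of the image class is therefore unbounded, and the class is not fixed.

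  It follows that $\theta$ permutes the classes which meet $F$. So every element of $\theta(F)$ fixes a vertex of the Bass--Serre tree of $F * \langle d \rangle$. A finitely generated group with this property fixes a common vertex \cite[Section~I.6.5]{Serre}. Since $\theta(F)$ is not cyclic, it lies in a conjugate of $F$. After composing $\theta$ with an inner automorphism, we may assume that $\theta(F) \subseteq F$. The same argument for $\theta^{-1}$ gives $F \subseteq \theta^{-1}(F) \subseteq hFh^{-1}$ for some $h$. Distinct conjugates of a free factor intersect trivially, so $\theta(F) = F$.

  Write $\theta(d) = uyv$ with $u,v \in F$, where the reduced word $y$ begins and ends with $d^{\pm1}$. Then $F$ and $y$ generate $F_n$. Write $y = y_0y_1y_0^{-1}$ without cancellation and with $y_1$ cyclically reduced. Attach to the one-vertex graph of $F$ an arc labeled $y_0$, and attach a cycle labeled $y_1$ at its end. This graph is folded, so it is the Stallings graph of $F_n$ and has only one vertex. Hence $y = d^{\pm1}$.

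  The automorphisms $\theta\lambda_w\theta^{-1}$ and $\lambda_w$ fix $F$ pointwise and differ by an inner automorphism, so they are equal. Evaluating $\theta\lambda_w = \lambda_w\theta$ at $d$ gives
  \begin{align*}
    \theta(w)^{-1}uyv = u\lambda_w(y)v \quad \text{for all } w \in F.
  \end{align*}
  If $y = d^{-1}$, then comparing the parts after $d^{-1}$ gives $v = wv$ for all $w$, which is absurd. So $y = d$, and comparing the parts before $d$ gives $\theta(w) = uwu^{-1}$. Thus $\theta = \iota_u\rho_{vu}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:aut}]
  Let $G$ be $\Aut(F_n)$ or $\Out(F_n)$. The map $w \mapsto \rho_w$ induces an embedding of $F$ in $G$; call its image $R$. By Lemma~\ref{lem:centralizer}, in $\Out(F_n)$ the group $R$ is the centralizer of the finitely many $\lambda_x$ with $x$ a basis letter of $F$. In $\Aut(F_n)$ it is the centralizer of these elements together with $\iota_a$ and $\iota_b$. Indeed, $\iota_g\rho_v$ commutes with $\iota_a$ and $\iota_b$ exactly when it fixes $a$ and $b$, that is, when $g = \eps$. In both cases membership in $R$ is expressed by finitely many equations.

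  Extend $\varphi$ and $\psi$ to $F_n$ by fixing $d$. Then $\varphi\rho_w\varphi^{-1} = \rho_{\varphi(w)}$ and $\psi\rho_w\psi^{-1} = \rho_{\psi(w)}$. Given an equation in $F$ twisted by $\{\varphi,\psi\}$, replace each coefficient $w$ by $\rho_w$, each $\varphi(X)$ by $\varphi X\varphi^{-1}$, and each $\psi(X)$ by $\psi X\psi^{-1}$. Require in addition that all unknowns lie in $R$. This system is solvable in $G$ if and only if the given equation is solvable in $F$. As $F$ has rank $n - 1 \geq 3$, Theorem~\ref{thm:main} applies.
\end{proof}

\section{Quadratic Twisted Equations}\label{sec:quadratic}
The decidable equation $u\,\theta(X) = Xv$ is quadratic, whereas the equation of Theorem~\ref{thm:main} is not. One might therefore hope that all quadratic twisted equations are decidable. This fails as well.

\begin{theorem}\label{thm:quadratic}
  There are $\theta_1,\ldots,\theta_k \in \Aut(F)$ and an integer $N$ for which it is undecidable, given $w \in F(a,b)$, whether the equation
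  \begin{align}\label{eq:quadratic}
    \prod_{i=1}^k X_i\theta_i(Y_i)X_i^{-1}Y_i^{-1} \cdot Z(cw)^NZ^{-1} = c^N
  \end{align}
  has a solution in $F$.
\end{theorem}

Fix a group $Q = \langle a,b \mid r_1,\ldots,r_m \rangle$ with undecidable word problem. It exists by the Novikov--Boone theorem and the Higman--Neumann--Neumann embedding theorem \cite[Chapter~IV]{LS}. For $g,h \in F(a,b)$, let $\mu_{g,h}$ send $c$ to $g^{-1}ch$ and fix the other basis letters. This defines a homomorphism from $F(a,b) \times F(a,b)$ to $\Aut(F)$. We set $k = m + 2$ and $N = 12k + 8$, and we let $\theta_1,\ldots,\theta_k$ be
\begin{align*}
  \mu_{a,a}, \quad \mu_{b,b}, \quad \mu_{\eps,r_1}, \quad \ldots, \quad \mu_{\eps,r_m}.
\end{align*}
The group $\Theta$ which they generate contains every $\mu_{g,g}\mu_{\eps,r_i}\mu_{g,g}^{-1} = \mu_{\eps,gr_ig^{-1}}$. Hence it contains $\mu_{\eps,w}$ whenever $w$ is trivial in $Q$.

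This is Mihailova's construction \cite{Mihailova}, which Bogopolski, Martino, and Ventura use to obtain subgroups of $\Aut(F_3)$ with undecidable orbit problem \cite{BMV}. What we add is that one equation can follow an arbitrarily long product of the generators of $\Theta$. The next lemma is an algebraic form of pushing a puncture around the handles of a surface. We write $\Cl(T)$ for the conjugacy class of $T$ in $F$.

\begin{lemma}\label{lem:push}
  Let $S_i = \{X\theta_i(Y)X^{-1}Y^{-1}\colon X,Y \in F\}$ and $S = S_1 \cdots S_k$. Then $S\Cl(T) = S\Cl(\theta(T))$ for all $T \in F$ and $\theta \in \Theta$.
\end{lemma}
\begin{proof}
  Fix $i$, and write $C(X,Y) = X\theta_i(Y)X^{-1}Y^{-1}$. We have
  \begin{align*}
    g\,C(X,Y)\,g^{-1} = C(gX\theta_i(g)^{-1},gYg^{-1}),
  \end{align*}
  so $S_i$ is invariant under conjugation. Subsets with this property commute with each other. It is thus enough to prove that $S_i\Cl(T) = \Cl(\theta_i(T))S_i$. This follows from the identity
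  \begin{align*}
    C(X,T'Y) \cdot T' = X\theta_i(T')X^{-1} \cdot C(X,Y).
  \end{align*}
  As $X$ and $Y$ range over $F$ and $T'$ ranges over $\Cl(T)$, the left side ranges over $S_i\Cl(T)$ and the right side over $\Cl(\theta_i(T))S_i$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:quadratic}]
  We show that \eqref{eq:quadratic} is solvable if and only if $w$ is trivial in $Q$. If $w$ is trivial in $Q$, then $\mu_{\eps,w} \in \Theta$. Since $\eps \in S$, Lemma~\ref{lem:push} gives $c^N \in S\Cl(c^N) = S\Cl((cw)^N)$. So a solution exists.

  Suppose then that $w$ is nontrivial in $Q$. We use a counting quasimorphism in the manner of Brooks \cite{Brooks}. Map $F$ onto $Q * \langle c \rangle$, erasing the basis letters other than $a$, $b$, and $c$. Every element of this free product has a unique expression
  \begin{align*}
    g = g_0c^{e_1}g_1 \cdots c^{e_n}g_n
  \end{align*}
  with $g_j \in Q$ and $e_j = \pm1$ such that $e_j = e_{j+1}$ whenever $0 < j < n$ and $g_j = \eps$. Let $f(g)$ be the sum of the numbers $e_j$ over those $j$ for which $0 < j < n$ and $g_j = \eps$. Clearly $f(g^{-1}) = -f(g)$. Each $\theta_i$ induces an automorphism of $Q * \langle c \rangle$ which replaces $g_1,\ldots,g_{n-1}$ by conjugates in $Q$, so it preserves $f$.

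  If no letter $c$ cancels in a product $gg'$, then $|f(gg') - f(g) - f(g')| \leq 1$. In general we can write $g = xy$ and $g' = y^{-1}x'$ so that no letter $c$ cancels in any of the products $xy$, $y^{-1}x'$, and $xx'$. Hence
  \begin{align*}
    |f(gg') - f(g) - f(g')| \leq 3 \quad \text{for all } g,g'.
  \end{align*}
  The left side of \eqref{eq:quadratic} is a product of $4k + 3$ factors. We have $f((cw)^N) = 0$, and the values of $f$ on the other factors cancel in pairs. So the value of $f$ on the left side is at most $3(4k+2) = 12k + 6$. On the right side it is $N - 1 = 12k + 7$. There is no solution.
\end{proof}

\section{Remarks on Generalizations}
The hypothesis of Dahmani and Guirardel concerns the group generated by the twisting automorphisms. It cannot be weakened to the requirement that each of them has finite order. Let $\sigma$ exchange $b$ and $c$, and let $\nu$ invert $a$. Then $\sigma$, $\nu$, and $\varphi\nu$ are involutions, and we have $\varphi = (\varphi\nu)\nu$ and $\psi = \sigma\varphi\sigma$. A composition of automorphisms can be applied one step at a time by introducing new unknowns. By Lemma~\ref{lem:single}, Theorem~\ref{thm:main} therefore holds also for equations twisted by these three involutions.

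Neither of our constructions carries over to rank two. The first uses a copy of $\Z^2$ in $\Out(F)$ and the second a copy of $F_2 \times F_2$. The group $\Out(F_2) \cong \mathrm{GL}_2(\Z)$ is virtually free and contains neither.

\section{Open Problems}
Theorem~\ref{thm:main} excludes a general algorithm and settles each fixed rank from three on. One nonabelian rank remains.

\begin{question}
  Is the solvability of twisted equations in $F_2$ decidable?
\end{question}

The argument of Section~\ref{sec:aut} works for any twisting automorphisms and also when $F$ has rank two. A negative answer would thus extend Theorem~\ref{thm:aut} to $n = 3$. The Diophantine problem of the virtually free group $\Out(F_2)$ is decidable by \cite{DG}.

Between the finite twisting groups of \cite{DG} and our group $\Z^2$ lies the infinite cyclic group. With one automorphism the labels of Section~\ref{sec:labeling} have only one coordinate, and no determinant appears.

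\begin{question}
  Is there a single automorphism $\theta$ of a free group such that equations twisted by $\{\theta\}$ are undecidable?
\end{question}

Finally, we do not know whether the restrictions of Theorems \ref{thm:main} and \ref{thm:quadratic} can be imposed together.

\begin{question}
  Are quadratic equations twisted by commuting automorphisms decidable?
\end{question}

\end{document}
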